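\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red,urlcolor=blue]{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\la}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fd}{\mathfrak d}
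\numberwithin{equation}{section}

\title[Macroscopic bounds for the inhomogeneous Landau--Coulomb equation]{Eventual macroscopic $L^\infty$ bounds for the inhomogeneous Landau--Coulomb equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study smooth solutions of the spatially inhomogeneous Landau--Coulomb equation on $\T^3\times\R^3$, with data of any size, under the single assumption that the mass and energy densities stay bounded from above. We prove that after a waiting time, determined by this bound and the initial entropy, the solution obeys an $L^\infty$ bound that depends only on the entropy. No higher moment, Lebesgue norm, entropy density bound or absence of vacuum is assumed. In particular such solutions cannot blow up after the waiting time. Under the usual hydrodynamic bounds the waiting time disappears at large velocities, and it can be made arbitrarily short when the spatial period is small. The main tool is an $\varepsilon$-regularity theorem which allows an unbounded diffusion matrix and needs ellipticity in only two directions. It is combined with a De Giorgi lemma that removes vacuum, and with a slowing-down estimate which shows that energy stored at high velocities cannot drive the solution away from equilibrium again.
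\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem formulation and main results}

The Landau--Coulomb equation describes a plasma whose particles travel freely and exchange velocity through grazing collisions. On the torus $\T^3=\R^3/\mathbb Z^3$ it reads
\begin{equation}\label{eq:landau}
 \cT f:=\partial_tf+v\cdot\nabla_xf=Q(f,f)=\nabla_v\cdot\bigl(A[f]\nabla_vf-f\nabla_va[f]\bigr),
\end{equation}
where, with convolutions in $v$,
\[
 A[f]=K*f,\qquad K(z)=\frac1{8\pi|z|}\Bigl(I_3-\frac{z\otimes z}{|z|^2}\Bigr),\qquad a[f]=\frac1{4\pi|\cdot|}*f .
\]
We have $\tr A[f]=a[f]$, $\diver A[f]=\nabla a[f]$ and $-\Delta a[f]=f$, so that $Q(f,f)=A[f]:D_v^2f+f^2$.

In this paper a \emph{solution} is positive and smooth, and it decays with all its derivatives faster than any power of $\la v=(1+|v|^2)^{1/2}$, locally uniformly in $(t,x)$. These properties are used only qualitatively. The scalings of \eqref{eq:landau} allow us to fix both the period and the mass, and we assume
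\begin{equation}\label{eq:norm}
 \iint f(0)\dd x\dd v=1,\qquad \iint f(0)\log f(0)\dd x\dd v\le H .
\end{equation}
Our standing hypothesis is that there is no implosion:
\begin{equation}\label{eq:E}
 \int_{\R^3}\la v^2f(t,x,v)\dd v\le E\qquad\text{for all }(t,x).
\end{equation}
For solutions independent of $x$, this is just conservation of mass and energy.

Let $\fM$ be the set of Maxwellians $\cM(v)$ of mass one with $\int\la v^2\cM\le E$ and $\int\cM\log\cM\le H$. Their parameters range over a compact set, and $\|\cM\|_{L^\infty}\le e^{H+3/2}$ for $\cM\in\fM$.

\begin{theorem}[Macroscopic $L^\infty$ bound after a waiting time]\label{thm:main}
For all $E,H$ and $\eta>0$ there is $T_*=T_*(E,H,\eta)$ such that every solution of \eqref{eq:landau}--\eqref{eq:E} on $[0,T)$, $T\le\infty$, satisfies
\[
 \|f(t)\|_{L^\infty(\T^3\times\R^3)}\le e^{H+3/2}+\eta\qquad\text{for }T_*\le t<T .
\]
More precisely, $\inf_{\cM\in\fM}\|f(t)-\cM\|_{L^\infty}\le\eta$ for these $t$. If $T=\infty$, then $f(t)$ converges uniformly to the Maxwellian with the mass, momentum and energy of $f(0)$.
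\end{theorem}

By \cite[Theorem 1.3]{GHS}, a maximal solution with a finite lifespan $T$ has $\int_0^T\|f(t)\|_{L^\infty}\dd t=\infty$. Hence a singularity that is not an implosion can occur only in an initial time interval, whose length does not depend on the regularity or the decay of the data.

The usual hydrodynamic bounds include, besides \eqref{eq:E}, the conditions $\int f\dd v\ge m_0>0$ and $\int f\log f\dd v\le H_0$. It is classical that they imply, for some $c_0=c_0(m_0,E,H_0)>0$,
\begin{equation}\label{eq:ND}
 \bigl|\{v\in B_{1/c_0}:f(t,x,v)\ge c_0\}\bigr|\ge c_0\qquad\text{for all }(t,x).
\end{equation}
Under this additional condition we also obtain bounds at early times.

\begin{theorem}\label{thm:early}
Let $f$ be a solution of \eqref{eq:landau}--\eqref{eq:ND} on $[0,T)$.
\begin{enumerate}
\item[(i)] There is $C=C(E,c_0)$ such that, for $0<t<T$,
\[
 f(t,x,v)\le C\bigl(t^{-1}+|v|^{-1}\bigr)\qquad\text{whenever }|v|\ge C(1+t^{-1}).
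\]
\item[(ii)] For every $\tau>0$ there is $C=C(E,H,c_0,\tau)$ with the following property. If $f$ is $q^{-1}\mathbb Z^3$-periodic in $x$ for an integer $q\ge C$, then $\|f(t)\|_{L^\infty}\le C$ for $\tau\le t<T$.
\end{enumerate}
\end{theorem}

Part (ii) concerns the weakly collisional regime, in which the period is small compared with the mean free path. Both theorems rest on a local statement. Put
\[
 \Omega_r=(-r,0]\times B_r,\qquad \cC_r=\Omega_r\times B_r .
\]

\begin{theorem}[$\varepsilon$-regularity]\label{thm:eps}
Let $f$ be a solution of \eqref{eq:landau} on $\overline{\Omega_1}\times\R^3$, and let $e\in S^2$ and $\lambda,\Lambda>0$. Assume that
\begin{gather}
 \int_{\R^3}\la v^{-1}f\dd v\le\Lambda\qquad\text{on }\Omega_1,\label{eq:H1}\\
 \xi^\top A\bigl[f\one_{\{f\le1\}\cup\{|v|\ge1\}}\bigr]\xi\ge\lambda|\xi\times e|^2\qquad\text{on }\cC_1,\text{ for all }\xi\in\R^3.\label{eq:H2}
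\end{gather}
There is $\varepsilon=\varepsilon(\lambda,\Lambda)>0$ such that $\int_{\cC_1}(f-1)_+\le\varepsilon$ implies $f\le4$ on $\cC_{1/2}$.
\end{theorem}

These are a priori estimates for smooth solutions, and $T_*$ is obtained by compactness, so it is not explicit. We do not prove that hydrodynamic bounds control $\|f(t)\|_{L^\infty}$ at \emph{every} positive time on a torus of fixed size. Theorems~\ref{thm:main} and~\ref{thm:early} reduce that open problem to bounded times and, for $t\ge\tau$, to bounded velocities.

\subsection{Background and related works}

For the homogeneous equation, Guillen and Silvestre \cite{GS} excluded blow-up. Golding, Gualdani and Loher \cite{GGL} asked whether mass, energy and entropy alone control the $L^\infty$ norm at positive times, and Xu \cite{Xu} recently showed that they do. That paper is our starting point. Both \cite{GS} and \cite{Xu} rely on a differential inequality for the Fisher information, which does not close in the presence of the transport term.

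For the inhomogeneous equation with moderately soft potentials, Cameron, Silvestre and Snelson \cite{CSS} derived $L^\infty$ bounds from the hydrodynamic bounds. In the Coulomb case those bounds are supercritical, and the results we know of assume more integrability. Bounded solutions are H\"older continuous \cite{GIMV}. Solutions can be continued under a bound in $L^\infty_{t,x}L^p_v$, $p>3/2$, together with a moment bound \cite{SS}, or under a bound in $L^1_tL^\infty_{x,v}$ \cite{GH,GHS}. The convergence theorem of Desvillettes and Villani \cite{DV} assumes smoothness, decay and positivity uniformly in time. To our knowledge, Theorem~\ref{thm:main} is the first global $L^\infty$ bound for large solutions of \eqref{eq:landau} on $\T^3$ in terms of macroscopic densities alone. Eventual regularity for the homogeneous equation was proved in \cite{DHJ}.

Several of our tools come from earlier work. Truncated entropies for the Landau equation were introduced in \cite{GGIV}, and localized or weighted in \cite{GIJV,Xu}. The idea of recovering a missing derivative from the high-density part of the entropy dissipation is due to Xu \cite[Section 6]{Xu}, and it uses a moment argument of Desvillettes \cite{D15}. Lemmas~\ref{lem:entropy} and~\ref{lem:nash} are local variants of Xu's estimates, and we prove them in full. Velocity averaging \cite{GLPS} was combined with De Giorgi's method in \cite{GIMV}, and our proof of Lemma~\ref{lem:av} is in the spirit of \cite{JV}. Proposition~\ref{prop:compact} is a version of results of Lions \cite{Lions} and Desvillettes \cite{D90}. The main theorem of \cite{Xu} is used only for Theorem~\ref{thm:early}(ii).

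\subsection{Main difficulties and proof strategy}\leavevmode

\medskip
\noindent\textbf{Difficulties:}
\begin{enumerate}
\item \emph{Unbounded coefficients.} Condition \eqref{eq:E} places $a[f]$ only in weak $L^3_v$, and $\nabla a[f]$ only in weak $L^{3/2}_v$. The linear theory of \cite{GIMV} does not apply, and the coefficient bounds that \cite{Xu} draws from the Fisher information are not available.
\item \emph{Degenerate diffusion.} At speed $R$ the radial diffusion may be as small as $R^{-3}$. Near vacuum there may be almost no diffusion at all.
\item \emph{Energy stored in the tail.} With only a second moment, a fixed part of the energy can stay at high velocities for an arbitrarily long time. We therefore cannot expect the relative entropy to be small after a time depending only on $E$ and $H$.
\end{enumerate}

\medskip
\noindent\textbf{Strategies and main innovations:}
\begin{enumerate}
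\item \emph{A De Giorgi scheme that uses only velocity averages (Sections~\ref{sec:prelim}--\ref{sec:tail}).} We prove no hypoelliptic estimate for $f$ itself. An $L^1$ averaging lemma shows that the set of $(t,x)$ at which a level set of $f$ is not small in $v$ has superlinearly small measure. At the other points a Nash inequality in $v$ gives the gain. This works with unbounded coefficients and two elliptic directions. It also gives lower bounds with no ellipticity assumption, because the degenerate points lie in the exceptional set. At speed $R$, the smallness required by Theorem~\ref{thm:eps} follows from \eqref{eq:E} on cells of size $R^{-1/2}$.
\item \emph{Small dissipation persists (Sections~\ref{sec:quiet}--\ref{sec:main}).} At the end of a time window with small entropy dissipation, the local estimates give two-sided bounds. During a long stretch of such windows, friction empties the intermediate velocities. The energy that remains in the tail is then too remote to affect the bulk quickly, and a truncated relative entropy shows that the stretch cannot end.
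\end{enumerate}
Section~\ref{sec:small} proves Theorem~\ref{thm:early}(ii).

\section{Renormalization and velocity averaging}\label{sec:prelim}

We write $A=A[f]$, $a=a[f]$, $Q=Q(f,f)$, $\nabla=\nabla_v$ and $s=\nabla\log f$. In double velocity integrals, $z=v-w$ and a star denotes evaluation at $w$. We set $|\xi|_K^2=\xi^\top K(z)\xi$ and $b_K(z)=\diver K(z)=-z/(4\pi|z|^3)$. The two weak forms of $Q$ are
\begin{align}
 \int Q\varphi\dd v&=-\iint ff_*\,\nabla\varphi^\top K(s-s_*)\dd v\dd w\label{eq:W1}\\
 &=\iint ff_*\bigl[K:D^2\varphi+b_K\cdot(\nabla\varphi-\nabla\varphi_*)\bigr]\dd v\dd w.\label{eq:W2}
\end{align}
The last bracket is bounded by $C\|D^2\varphi\|_\infty|z|^{-1}$. The total entropy decreases at the rate $\int\cD(f)\dd x$, where $\cD(f)=\frac12\iint ff_*|s-s_*|_K^2$. Thus \eqref{eq:norm} and \eqref{eq:E} give
\begin{equation}\label{eq:budget}
 \sup_t\iint f|\log f|\dd x\dd v+\int_0^T\!\!\int_{\T^3}\cD(f)\dd x\dd t\le C_{E,H}.
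\end{equation}
For $\theta,r>0$, equation \eqref{eq:landau} is invariant under
\begin{equation}\label{eq:scaling}
 \tilde f(t,x,v)=\theta f(t_0+\theta t,\;x_0+\theta tv_0+\theta rx,\;v_0+rv),
\end{equation}
and $A[\tilde f]=\theta r^{-2}A[f]$ at corresponding points.

If $S\subset B_{1/c_0}$ and $|S|\ge c_0/2$, then
\begin{equation}\label{eq:ell}
 \xi^\top A[\one_S](v)\xi\ge c\la v^{-3}\int_S|\xi\times(v-w)|^2\dd w\ge c'\la v^{-3}\bigl(|\xi|^2+|\xi\times v|^2\bigr),
\end{equation}
with constants depending on $c_0$. Indeed, half of $S$ lies outside a thin cylinder around $v+\R\xi$, so the integral controls $|\xi|^2$. It then controls $|\xi\times v|^2$, since $|\xi\times v|\le|\xi\times(v-w)|+|\xi|/c_0$.

Under \eqref{eq:H1}, splitting the convolutions at $|w|=2$ gives, on $\Omega_1$,
\begin{equation}\label{eq:coef}
 \int_{B_2}f\dd v+\int_{B_1}a\dd v+\sup_{B_1}\bigl(a[l]+|\nabla a[l]|\bigr)\le C_\Lambda\qquad\text{whenever }0\le l\le\min(f,4).
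\end{equation}

\subsection{The renormalized equation}

Let $\beta\ge0$ be $C^1$ and piecewise $C^2$, and write $\beta=\beta(f)$. From $\diver A=\nabla a$ and $-\Delta a=f$ we obtain
\begin{equation}\label{eq:renorm}
 \cT\beta+\beta''A\nabla f\cdot\nabla f=2\nabla\cdot(A\nabla\beta)-D^2:(A\beta)+f(f\beta'-\beta).
\end{equation}
By a \emph{cutoff} we mean a smooth function $0\le\zeta\le1$ on $\{t\le0\}$ whose support lies in $\cC_1$. Testing \eqref{eq:renorm} with $\zeta$ and dropping the term at $t=0$ gives
\begin{equation}\label{eq:cacc}
 \int\zeta\beta''A\nabla f\cdot\nabla f\le\int\Bigl[\beta\cT\zeta-2A\nabla\beta\cdot\nabla\zeta-\beta A:D^2\zeta+\zeta f(f\beta'-\beta)\Bigr].
\end{equation}
Take $\beta=u^2$ with $u=(k-f)_+$, and replace $\zeta$ by $\zeta^4$. The last term is then nonpositive, and Cauchy--Schwarz gives
\begin{equation}\label{eq:cacclow}
 \int\zeta^4A\nabla u\cdot\nabla u\le C\bigl(1+\|\zeta\|_{C^2}^2\bigr)\int\zeta^2u^2(1+a).
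\end{equation}

\subsection{An averaging lemma}

\begin{lemma}\label{lem:av}
Let $0\le\Phi\le1$ be Lipschitz on $\{t\le0\}$ with $\cT\Phi=\sum_{|\alpha|\le2}\partial_v^\alpha G_\alpha$. Assume that $\Phi$ and the $G_\alpha$ vanish outside $\cC_1$, and that $\|\Phi\|_{L^1}+\sum\|G_\alpha\|_{L^1}\le U$. Then $m=\int\Phi\dd v$ satisfies
\begin{equation}\label{eq:av}
 |\{(t,x):m>\sigma\}|\le C\sigma^{-3}U^{19/18}\qquad(0<\sigma\le1).
\end{equation}
For fixed $U$, the set of all such $m$ is relatively compact in $L^1(\Omega_1)$.
\end{lemma}

\begin{proof}
Integration along characteristics shows that $m=m_1+m_2$ for every $h>0$, where
\begin{align*}
 m_1&=\frac1h\int_0^h\!\!\int\Phi(t-\tau,x-\tau v,v)\dd v\dd\tau,\\
 m_2&=\sum_{|\alpha|\le2}\partial_x^\alpha\int_0^h\Bigl(1-\frac\tau h\Bigr)\tau^{|\alpha|}\int G_\alpha(t-\tau,x-\tau v,v)\dd v\dd\tau .
\end{align*}
Let $P_N$ be a smooth Littlewood--Paley projection in $x$ onto frequencies $|\xi|\sim N\ge1$. Then $\|P_Nm_2\|_{L^1}\le Ch(1+hN)^2U$. For $m_1$, extend $\Phi$ by zero to $t>0$ and use Plancherel's theorem in $(t,x)$. Since $\int_{B_1}\min(1,|h(\nu+v\cdot\xi)|^{-2})\dd v\le C/(h|\xi|)$ for all $\nu\in\R$, we get $\|P_Nm_1\|_{L^2}^2\le C(hN)^{-1}U$.

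Choose $h=N^{-5/6}$ and sum over $N=2^j/\ell$, $j\ge0$, where $0<\ell\le1$. If $m_\ell$ denotes the remaining low-frequency part, then
\begin{equation}\label{eq:split}
 m=m_\ell+m'+m'',\qquad\|m'\|_{L^1}\le C\ell^{1/2}U,\qquad\|m''\|_{L^2}^2\le C\ell^{1/6}U .
\end{equation}
We also have $\partial_tm+\diver_x\int v\Phi\dd v=\int G_0\dd v$. So $m_\ell$ is bounded in $W^{1,1}(\Omega_1)$ for fixed $\ell$, and compactness follows from \eqref{eq:split}.

The same equation gives $\sup_t\int m\dd x\le U$, and hence $|m_\ell|\le C_0\ell^{-3}U$. If $2C_0U\le\sigma$, take $\ell^3=2C_0U/\sigma$. Chebyshev's inequality and \eqref{eq:split} then give $|\{m>\sigma\}|\le C\sigma^{-2}\ell^{1/6}U$, which implies \eqref{eq:av}. Otherwise \eqref{eq:av} follows from $|\{m>\sigma\}|\le U/\sigma$.
\end{proof}

By \eqref{eq:renorm}, the lemma applies to $\Phi=\zeta\beta(f)$ when $0\le\beta\le1$, with
\begin{equation}\label{eq:U}
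 U=C\|\zeta\|_{C^2}\int_{\supp\zeta}\Bigl[|\beta''|A\nabla f\cdot\nabla f+|A\nabla\beta|+(1+a)\beta+f|f\beta'-\beta|\Bigr].
\end{equation}

\section{Local truncated entropy and a mixed Nash inequality}\label{sec:nash}

In this section $(t,x)$ is fixed, \eqref{eq:H1} and \eqref{eq:H2} hold with $e=e_1$, and $1\le k\le4$. Set
\[
 F=f\one_{\{f>k\}},\qquad l=f-F,\qquad g=(f-k)_+,\qquad L=\log_+(f/k),\qquad\psi_k(f)=FL-g .
\]
Then $Fs=\nabla g$, $ls=\nabla\min(f,k)$ and $\psi_k'(f)=L$. For $0\le\rho\le1$ define
\[
 \mu_\rho=\int_{B_\rho}F,\qquad X_\rho=\int_{B_\rho}F(s_2^2+s_3^2),\qquad\cD_\rho=\frac12\iint_{B_\rho\times B_\rho}FF_*|s-s_*|_K^2,
\]
and $\cB_\rho=\mu_\rho+X_\rho+\cD_\rho$. These quantities decrease when $\rho$ decreases or $k$ increases.

\begin{lemma}\label{lem:entropy}
If $p\in C_c^\infty(B_1)$, $0\le p\le1$ and $p=1$ on $B_\rho$, then
\[
 \int Q\,p^2L\dd v+\frac\lambda2X_\rho+\frac12\cD_\rho\le C_\Lambda\bigl(1+\|\nabla p\|_\infty^2\bigr)\int_{\supp p}F^{21/20}(1+a)\dd v .
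\]
\end{lemma}

\begin{proof}
Call a term \emph{admissible} if it is bounded by the right-hand side, and note that $F(1+L^2)\le CF^{21/20}$. By \eqref{eq:W1},
\[
 \int Q\,p^2L=-\iint F(l_*+F_*)\,(p^2s+2pL\nabla p)^\top K(s-s_*)=:I_{\rm low}+I_{\rm high}.
\]
Put $a_k=a[\min(f,k)]$. An integration by parts, using $-\Delta a_k=k$ on $\{f>k\}$, gives
\[
 I_{\rm low}=-\int F(p^2s+2pL\nabla p)^\top A[l]s+k\int p^2g+2\int p\,\psi_k\nabla p\cdot\nabla a_k .
\]
By Cauchy--Schwarz and \eqref{eq:coef}, $I_{\rm low}\le-\frac12\int p^2Fs^\top A[l]s$ up to admissible terms.

Next let $\omega=ps-p_*s_*$, so that $p(s-s_*)=\omega-(p-p_*)s_*$. Symmetrizing in $(v,w)$, we find
\begin{align*}
 I_{\rm high}={}&-\frac12\iint FF_*|\omega|_K^2+\frac12\iint(p-p_*)^2\nabla g^\top K\nabla g_*\\
 &-2\iint FF_*L\nabla p^\top K\omega+2\iint FL(p-p_*)\nabla p^\top K\nabla g_* .
\end{align*}
In the second and fourth terms we move the derivatives off $g$ and $g_*$. The resulting kernels are bounded by $C\|\nabla p\|_\infty^2|z|^{-1}$, and they vanish unless $v$ or $w$ lies in $\supp p$. Both terms are therefore admissible. The third term is at most $\frac14\iint FF_*|\omega|_K^2+4\int FL^2|\nabla p|^2a$.

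Finally, we keep only the pairs in $B_\rho\times B_\rho$ and the pairs with exactly one point in $B_1$:
\[
 \frac14\iint FF_*|\omega|_K^2\ge\frac12\cD_\rho+\frac12\int p^2Fs^\top A[F\one_{\{|v|\ge1\}}]s .
\]
The lemma follows, since \eqref{eq:H2} gives $s^\top A[l+F\one_{\{|v|\ge1\}}]s\ge\lambda(s_2^2+s_3^2)$ on $B_1$.
\end{proof}

In the rest of this section and in the next, $d\in(0,1]$ is the gap between two radii or levels. We write $X\lesssim Y$ for $X\le Cd^{-N}Y$, where $N$ is a numerical constant and $C$ depends only on the parameters of the statement being proved.

\begin{lemma}\label{lem:nash}
For $0<d<\rho\le1$,
\[
 \int_{B_{\rho-d}}(\sqrt f-\sqrt k)_+^{14/5}\dd v\lesssim\mu_\rho^{2/5}\cB_\rho^{4/5}.
\]
\end{lemma}

\begin{proof}
We drop the index $\rho$. Let $\chi\in C_c^\infty(B_\rho)$ satisfy $0\le\chi\le1$, $|\nabla\chi|\le2/d$ and $\chi=1$ on $B_{\rho-d}$. Put $u=\chi(\sqrt f-\sqrt k)_+$ and $n=\int u^2\le\mu\le C_\Lambda$. We may assume $n>0$. For each $j$,
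\begin{equation}\label{eq:du}
 \|\partial_ju\|_2^2\lesssim\int_{B_\rho}Fs_j^2+\mu .
\end{equation}
Let $\bar w$ be the mean of $w_2$ for the measure $\chi^2F\dd w$, and let $P=\int\chi^2F(w_2-\bar w)^2\dd w$. Since $n=-2\int(w_2-\bar w)u\,\partial_2u$, we have $n^2\lesssim P\cB$.

For $v\in B_\rho$ consider
\[
 J(v)=\int\chi_*^2F_*(w_2-\bar w)\bigl[z_1(s_2-s_{2*})-z_2(s_1-s_{1*})\bigr]\dd w .
\]
The bracket is a component of $z\times(s-s_*)$, and $|z\times\xi|^2=8\pi|z|^3|\xi|_K^2$. Hence $\int_{B_\rho}FJ^2\le CP\cB$. Now expand the bracket, and integrate by parts in the terms that contain $F_*s_*=\nabla g_*$. This gives
\[
 J(v)=Ps_1(v)+P's_2(v)+O(\mu/d),\qquad|P'|^2\le4\mu P .
\]
Solving for $s_1$, we obtain
\[
 \int_{B_\rho}Fs_1^2\lesssim\frac{\cB}{P}+\frac{\mu X}{P}+\frac{\mu^3}{P^2}\lesssim\frac{\mu^2\cB^2}{n^4}.
\]
The last quantity is at least $1$. By \eqref{eq:du} and the anisotropic Sobolev inequality,
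\[
 \int u^6\le C\prod_{j=1}^3\|\partial_ju\|_2^2\lesssim\mu^2\cB^4n^{-4}.
\]
H\"older's inequality $\int u^{14/5}\le n^{4/5}(\int u^6)^{1/5}$ cancels the power of $n$ and completes the proof.
\end{proof}

\section{Two De Giorgi iterations}\label{sec:DG}

\subsection{Proof of Theorem~\ref{thm:eps}}

After a rotation, $e=e_1$. For $0\le\vartheta\le1$ set
\[
 Y(\vartheta)=\int_{\cC_{1-\vartheta/2}}f^{7/5}\one_{\{f>2+2\vartheta\}} .
\]
Fix $\vartheta<\vartheta'$, and write $d=\vartheta'-\vartheta$ and $Y=Y(\vartheta)$. For $i=0,\dots,4$ let $\vartheta_i=\vartheta+id/4$, $k_i=2+2\vartheta_i$ and $F_i=f\one_{\{f>k_i\}}$. Let $\cC^i=\Omega^i\times B^i$ be the cylinder of radius $1-\vartheta_i/2$, and put $y(t,x)=\int_{B^0}F_0^{7/5}\dd v$.

\medskip
\noindent\emph{Step 1: the error terms.} By \eqref{eq:H1} and \eqref{eq:coef}, $a\le a[F_0\one_{B^0}]+C/d$ on $B^1$. The Hardy--Littlewood--Sobolev inequality and interpolation give, with all norms taken on $B^0$,
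\[
 \int_{B^0}F_0^{21/20}a[F_0\one_{B^0}]\le C\|F_0^{21/20}\|_{4/3}\|F_0\|_{12/11}\le Cy^{23/24}\|F_0\|_1^{17/24}\le Cy,
\]
because $\|F_0\|_1\le\min(y,C_\Lambda)$. Therefore
\begin{equation}\label{eq:err}
 \int_{\cC^1}F_0^{21/20}(1+a)\lesssim Y .
\end{equation}

\noindent\emph{Step 2: the gain in $v$.} Let $\zeta$ be a cutoff supported in $\cC^1$ and equal to $1$ on $\cC^2$. At the level $k_0$ we have $\cT\psi_{k_0}(f)=LQ$, so $-\int Q\zeta^2L\le\int\psi_{k_0}\cT\zeta^2\lesssim Y$. Lemma~\ref{lem:entropy} and \eqref{eq:err} give $\int_{\Omega^2}\cB\lesssim Y$, where $\cB$ is taken at the level $k_0$ on the ball $B^2$.

Apply Lemma~\ref{lem:nash} at the level $k_3$ on $B^4\subset B^3$, and use $F_4\lesssim(\sqrt f-\sqrt{k_3})_+^2$. With $\mu=\int_{B^3}F_3\dd v$, H\"older's inequality in $(t,x)$ yields
\begin{equation}\label{eq:step2}
 Y(\vartheta')\lesssim\Bigl(\int_{\Omega^3}\mu^2\Bigr)^{1/5}Y^{4/5}.
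\end{equation}

\noindent\emph{Step 3: the gain in $(t,x)$.} We first show that
\begin{equation}\label{eq:band}
 \int_{\cC^2\cap\{k_0<f<k_3\}}A\nabla f\cdot\nabla f\lesssim Y .
\end{equation}
Use \eqref{eq:cacc} with the same $\zeta$, and with the convex function $\beta$ that vanishes on $[0,k_0]$ and has $\beta''=(k_3-k_0)^{-1}\one_{(k_0,k_3)}$. It satisfies
\[
 0\le\beta\le F_0,\qquad0\le f\beta'-\beta\le4\cdot\one_{\{f>k_0\}},\qquad0\le f-\beta\le\min(f,4).
\]
After an integration by parts in $\int A\nabla\beta\cdot\nabla\zeta$, every term is controlled by \eqref{eq:err} except the one containing $\nabla a$. For that term we write
\[
 2\int\beta\nabla a\cdot\nabla\zeta\dd v=2\int\beta\nabla a[f-\beta]\cdot\nabla\zeta\dd v+\iint\beta\beta_*\,b_K\cdot(\nabla\zeta-\nabla\zeta_*)\dd v\dd w .
\]
By \eqref{eq:coef}, this is $\lesssim\int_{B^1}F_0(1+a)\dd v$. So \eqref{eq:band} holds.

Now let $\beta$ instead be a smooth step, equal to $0$ below $k_0$ and to $1$ above $k_3$. Let $\zeta_1$ be a cutoff supported in $\cC^2$ and equal to $1$ on $\cC^3$. We have $|A\nabla\beta|\le|\beta'|(a+A\nabla f\cdot\nabla f)$. Hence \eqref{eq:U}, \eqref{eq:err} and \eqref{eq:band} show that Lemma~\ref{lem:av} applies to $m=\int\zeta_1\beta\dd v$ with $U\lesssim Y$.

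On $\Omega^3$ we have $|\{v\in B^3:f>k_3\}|\le m$. Thus $\mu\le m^{2/7}y^{5/7}$, and $\mu^2\le C\mu^{7/5}\le Cm^{2/5}y$. We use this bound where $m\le\sigma$, and $\mu\le C_\Lambda$ elsewhere:
\[
 \int_{\Omega^3}\mu^2\lesssim\sigma^{2/5}Y+\sigma^{-3}Y^{19/18}.
\]
If $Y\le1$, the choice $\sigma=Y^{1/72}$ and \eqref{eq:step2} give
\begin{equation}\label{eq:super}
 Y(\vartheta')\lesssim Y(\vartheta)^{1+1/900}.
\end{equation}

\noindent\emph{Step 4: iteration.} Since $F_3\le2(f-1)_+$, we also have $\int\mu^2\le C\varepsilon$. Then \eqref{eq:step2} gives
\[
 Y(2^{-j})\le C2^{Nj}\varepsilon^{1/5}Y(2^{-j-1})^{4/5}\qquad(j\ge1).
\]
As $Y(0)<\infty$, iterating this inequality yields $Y(1/2)\le C\varepsilon$. Now apply \eqref{eq:super} along the sequence $\vartheta=1-2^{-j}$. If $\varepsilon$ is small, then $Y(1-2^{-j})\to0$. Hence $Y(1)=0$, that is, $f\le4$ on $\cC_{1/2}$.\qed

\subsection{Removal of vacuum}

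The next statement assumes no ellipticity.

\begin{proposition}\label{prop:lower}
Let $f$ be a solution on $\overline{\Omega_1}\times\R^3$ satisfying \eqref{eq:H1}, and let $0<\kappa\le1$. There is $\varepsilon=\varepsilon(\kappa,\Lambda)>0$ such that $\int_{\cC_1}(\kappa-f)_+\le\varepsilon$ implies $f\ge\kappa/2$ on $\cC_{1/2}$.
\end{proposition}

\begin{proof}
Put $k(\vartheta)=\kappa(3-\vartheta)/4$ and $Z(\vartheta)=|\cC_{1-\vartheta/2}\cap\{f<k(\vartheta)\}|$, so that $Z(0)\le4\varepsilon/\kappa$. Fix $0\le\vartheta<\vartheta'\le1$, and write $d=\vartheta'-\vartheta$, $Z=Z(\vartheta)$ and $u=(k(\vartheta)-f)_+$. Let $\cC^i=\Omega^i\times B^i$, $i=0,1,2$, be the cylinders corresponding to $\vartheta+id/2$.

Call $(t,x)\in\Omega^0$ \emph{degenerate} if $f(t,x,\cdot)<\kappa/4$ on at least half of $B_{1/2}$. The degenerate points have measure at most $CZ$. At all other points, \eqref{eq:ell} gives $A\ge c\kappa I_3$ on $B_1$.

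Let $\zeta$ be a cutoff supported in $\cC^0$ and equal to $1$ on $\cC^1$. Set $I=\int\zeta^4A\nabla u\cdot\nabla u$ and $J=\int a\zeta^2u^2$. By \eqref{eq:cacclow}, $I\lesssim Z+J$. By \eqref{eq:coef}, the degenerate points contribute at most $CZ$ to $J$.

The inequalities of Hardy, Minkowski and Poincar\'e, together with \eqref{eq:H1}, give $\|a\phi\|_{L^2_v}\le C_\Lambda\|\nabla\phi\|_{L^2_v}$ for $\phi\in H_0^1(B_1)$. Hence
\[
 \int a\zeta^2u^2\dd v\le C\|\nabla(\zeta^2u)\|_{L^2_v}\|u\|_{L^2_v(B^0)} .
\]
Using this at the nondegenerate points, we get $J\lesssim Z+(IZ)^{1/2}$. It follows that $I+J\lesssim Z$.

Let $\zeta_1$ be a cutoff supported in $\cC^1$ and equal to $1$ on $\cC^2$. We have $|A\nabla u^2|\le au^2+A\nabla u\cdot\nabla u$. So by \eqref{eq:U}, Lemma~\ref{lem:av} applies to $m=\int\zeta_1^2u^2\dd v$ with $U\lesssim Z$.

At a degenerate point of $\Omega^2$ we have $m\ge\sigma_0:=\kappa^2|B_{1/2}|/32$. If $\sigma<\sigma_0$, the points of $\Omega^2\cap\{m\le\sigma\}$ are therefore nondegenerate. At these points the Gagliardo--Nirenberg inequality gives
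\[
 |\{v\in B^2:f<k(\vartheta')\}|\lesssim\int(\zeta_1u)^{10/3}\dd v\lesssim\sigma^{2/3}\int_{B^1}\bigl(A\nabla u\cdot\nabla u+u^2\bigr)\dd v .
\]
Consequently $Z(\vartheta')\lesssim\sigma^{2/3}Z+\sigma^{-3}Z^{19/18}$. For small $\varepsilon$ we may take $\sigma=Z^{1/72}$, and then $Z(\vartheta')\lesssim Z(\vartheta)^{1+1/108}$. Iterating along $\vartheta=1-2^{-j}$ gives $Z(1)=0$.
\end{proof}

\section{Bounds in the velocity tail and in the bulk}\label{sec:tail}

\begin{proposition}\label{prop:upper}
Let $f$ be a solution satisfying \eqref{eq:E} and \eqref{eq:ND} on $[t_0-\theta,t_0]\times\T^3$.
\begin{enumerate}
\item[(a)] There is $C_1=C_1(E,c_0)\ge1$ such that $f(t_0,x,v)\le4/\theta$ for $|v|\ge C_1(\theta+\theta^{-1})$.
\item[(b)] If $\theta\le c_0/(2E)$, there is $\varepsilon=\varepsilon(\theta,E,c_0)>0$ such that
\[
 \int_{t_0-\theta}^{t_0}\iint(f-\theta^{-1})_+\dd x\dd v\dd t\le\varepsilon\quad\text{implies}\quad\|f(t_0)\|_{L^\infty}\le4/\theta .
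\]
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $R=|v_0|\ge C_1(\theta+\theta^{-1})$, and use \eqref{eq:scaling} with $r=(\theta/R)^{1/2}$. Then $r\le1\le R/2$, $\theta r^{-2}=R$ and $Rr\ge C_1^{1/2}$. By \eqref{eq:E}, the ball $B_{R/2}(v_0)$ carries mass at most $4E/R^2$ at each $(t,x)$. Hence
\[
 \int\frac{\tilde f}{\la v}\dd v=R\int\frac{f(w)\dd w}{(r^2+|w-v_0|^2)^{1/2}}\le2E+\frac{4E}{Rr}\le6E,\qquad\int_{B_1}\tilde f\dd v\le\frac{4E}{Rr}\le\frac{4E}{C_1^{1/2}} .
\]
For large $C_1$, the set in \eqref{eq:ND} does not meet $B_r(v_0)$. So \eqref{eq:ell} gives, for $v\in B_1$,
\[
 \xi^\top A[\tilde f\one_{\{|v|\ge1\}}](v)\,\xi\ge cR^{-2}\bigl(|\xi|^2+|\xi\times(v_0+rv)|^2\bigr)\ge\frac c2\Bigl|\xi\times\frac{v_0}R\Bigr|^2,
\]
with $c=c(c_0)$. Thus \eqref{eq:H1} and \eqref{eq:H2} hold with constants independent of $C_1$, and the smallness condition holds once $C_1$ is large. Theorem~\ref{thm:eps} gives $\tilde f(0,0,0)\le4$.

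(b) By (a), it suffices to consider $|v_0|\le C_1(\theta+\theta^{-1})$. Use \eqref{eq:scaling} with $r=1$, so that \eqref{eq:H1} holds with $\Lambda=\theta E$. Since $|\{v:f>1/\theta\}|\le E\theta\le c_0/2$, the set $\{v\in B_{1/c_0}:c_0\le f\le1/\theta\}$ has measure at least $c_0/2$. Now \eqref{eq:ell} gives \eqref{eq:H2}, and Theorem~\ref{thm:eps} applies again.
\end{proof}

Theorem~\ref{thm:early}(i) follows from (a) with $\theta=\min\{t,|v|/(2C_1)\}$.

\section{Compactness and windows of small dissipation}\label{sec:quiet}

\begin{proposition}\label{prop:compact}
Let $f_n$ be solutions of \eqref{eq:landau}--\eqref{eq:E} on a fixed interval $I=[0,\tau]$. Then a subsequence converges in $L^1(I\times\T^3\times\R^3)$. If moreover $\int_I\int\cD(f_n)\dd x\dd t\to0$, then the limit is an element of $\fM$, independent of $t$ and $x$.
\end{proposition}

\begin{proof}
\emph{Step 1: compactness.} Fix $k>0$ and put $u_n=(k-f_n)_+$. Apply \eqref{eq:cacclow} and \eqref{eq:coef} on the images of $\cC_1$ under \eqref{eq:scaling}. They show that $A[f_n]\nabla u_n\cdot\nabla u_n$ and $a[f_n]$ are locally bounded in $L^1$ on $\{t>0\}$. By Lemma~\ref{lem:av} and \eqref{eq:U}, every velocity average of $u_n^2$ against a test function is relatively compact in $L^1_{\rm loc}$. The same is then true of any fixed mollification of $u_n^2$ in $v$.

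It remains to see that these mollifications approximate $u_n^2$ uniformly in $n$. Given $\eta>0$, we divide the points $(t,x)$ into three classes.
\begin{itemize}
\item Where $\int f_n\dd v<\eta$, we have $\|u_n^2-k^2\|_{L^1_v}\le2k\eta$.
\item The points where $\int f_n|\log f_n|\dd v>1/\eta$ have measure at most $C\eta$, by \eqref{eq:budget}.
\item At the other points \eqref{eq:ND} holds with $c_0=c_0(\eta,E)$. By \eqref{eq:ell}, $\nabla u_n$ is locally bounded in $L^2$ over this class.
\end{itemize}
Hence $u_n^2$ is relatively compact in $L^1_{\rm loc}$ for every $k$, and a subsequence of $f_n$ converges almost everywhere. By \eqref{eq:budget}, \eqref{eq:E} and Vitali's theorem, it converges in $L^1$ to some $f$. For almost every $t$, the limit has mass one, entropy at most $H$, and $\iint\la v^2f\le E$.

\medskip
\noindent\emph{Step 2: the limit equation.} Assume that the dissipation tends to zero. Symmetrizing \eqref{eq:W1} gives $|\int Q(f_n,f_n)\varphi\dd v|\le C_\varphi E\,\cD(f_n)^{1/2}$ for every test function $\varphi$. So $\cT f=0$, that is, $f(t,x,v)=f^0(x-tv,v)$. Moreover,
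\[
 \iint_{B_R\times B_R}\bigl|z\times(\nabla_v-\nabla_w)(f_nf_{n*})\bigr|\dd v\dd w\le C_RE\,\cD(f_n)^{1/2}.
\]
Thus for almost every $(t,x)$ the product $ff_*$ depends only on $v+w$ and $|z|$. This is Boltzmann's functional equation, so $f(t,x,\cdot)$ is a Maxwellian or zero (see \cite{Villani}).

\medskip
\noindent\emph{Step 3: rigidity.} Let $\phi(x,v)$ be real and measurable, and let $q\ge1$. Suppose that for almost every $(v_0,\dots,v_q)$ there are numbers $c_i$ with
\begin{equation}\label{eq:frechet}
 \phi(x-tv_0,v_0)=\sum_{i=1}^qc_i\phi(x-tv_i,v_i)\qquad\text{for a.e. }(t,x)\in I\times\T^3 .
\end{equation}
We claim that $\phi$ is independent of $x$.

Take finite differences in $(t,x)$ with small steps $h_i(1,v_i)$, $i=1,\dots,q$. They annihilate the right-hand side of \eqref{eq:frechet}. So the $q$-fold difference of $\phi(\cdot,v_0)$ with steps $h_i(v_i-v_0)$ vanishes. These $q$-tuples of steps are dense in $(\R^3)^q$, and translations are continuous in measure. Hence all $q$-fold differences vanish, and every $(q-1)$-fold difference is constant. A constant difference of a measurable function on $\T^3$ is zero, since a function and its translate have the same distribution. The claim follows by descending induction on $q$.

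Apply the claim first to $\phi=\one_{\{f^0>0\}}$ with $q=1$. Since the mass is one, it shows that $f>0$ almost everywhere. Then apply it to $\phi=\log f^0$ with $q=5$. Here \eqref{eq:frechet} holds because five generic vectors $(1,v_i,|v_i|^2)$ span $\R^5$. So $f$ is independent of $(t,x)$, and $f\in\fM$.
\end{proof}

For $t\ge3$ define
\[
 \fd(t)=\int_{t-3}^t\int_{\T^3}\cD(f)\dd x\dd t' .
\]

\begin{proposition}\label{prop:quiet}
There are $\kappa,K_0,\delta_0>0$, depending only on $E$ and $H$, such that every solution of \eqref{eq:landau}--\eqref{eq:E} with $\fd(t)\le\delta_0$ satisfies
\begin{equation}\label{eq:two}
 \kappa\one_{B_{1/2}}(v)\le f(t,x,v)\le K_0\qquad\text{for all }(x,v).
\end{equation}
If $f_n$ are such solutions and $\fd_n(t_n)\to0$, then a subsequence of $f_n(t_n)$ converges locally uniformly to an element of $\fM$.
\end{proposition}

\begin{proof}
Choose $\kappa\le1/2$ such that $\cM\ge2\kappa$ on $B_1$ for all $\cM\in\fM$. Put $\theta=\min\{\kappa/(2E),e^{-H-3/2}\}$ and $K_0=4/\theta$. If $\delta_0$ is small, Proposition~\ref{prop:compact} shows that $f$ is as close as we wish in $L^1([t-3,t]\times\T^3\times\R^3)$ to some $\cM\in\fM$.

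Proposition~\ref{prop:lower}, applied at the level $2\kappa$, then gives the lower bound on $[t-2,t]$. In particular \eqref{eq:ND} holds there with $c_0=\kappa$. Since $\cM\le1/\theta$, Proposition~\ref{prop:upper}(b) gives the upper bound on $[t-1,t]$.

On the last interval, write the equation as $\cT f=\nabla\cdot(A\nabla f)-\nabla a\cdot\nabla f+f^2$. The coefficients and the source are bounded, and $A$ is uniformly elliptic for bounded $v$. Bounded solutions of such equations satisfy an interior H\"older estimate, up to the final time, that depends only on these bounds \cite{GIMV}. Together with Proposition~\ref{prop:compact}, this proves the last assertion.
\end{proof}

\section{Slowing down of the tail and proof of Theorem~\ref{thm:main}}\label{sec:main}

In this section $f$ is a solution of \eqref{eq:landau}--\eqref{eq:E}, and constants depend only on $E$ and $H$. Let
\[
 M_R(t)=\int_{\T^3}\int_{|v|>R}f\dd v\dd x .
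\]
The energy gives $M_R\le ER^{-2}$. Any better exponent makes the energy uniformly integrable, and the next lemma provides one.

\begin{lemma}\label{lem:slow}
Suppose that \eqref{eq:two} holds on $[t_1,t_2]$. Then for $R\ge1$,
\[
 M_{2R}(t_2)\le M_{R_1}(t_1)+CR^{-7/3},\qquad R_1^3=R^3+c(t_2-t_1).
\]
\end{lemma}

\begin{proof}
Let $\Theta$ be smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $\varrho(t)^3=R^3+c(t_2-t)$ and $\phi=\Theta(|v|/\varrho(t))$, and let $\phi'\ge0$ be the radial derivative. Then
\[
 \partial_t\phi\le c\varrho^{-2}\phi' .
\]
Fix $(t,x)$ and use \eqref{eq:W2}. The function $f_\varrho=f\one_{\{|v|>\varrho/2\}}$ has mass at most $C\varrho^{-2}$ and is bounded by $K_0$, so $a[f_\varrho]\le C\varrho^{-4/3}$. The pairs with $|v|,|w|>\varrho/2$ therefore contribute at most
\[
 C\varrho^{-2}\int f_\varrho\,a[f_\varrho]\dd v\le C\varrho^{-16/3}.
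\]
By symmetry, the remaining pairs contribute
\[
 \int_{\varrho\le|v|\le2\varrho}\int_{|w|\le\varrho/2}ff_*\bigl[K:D^2\phi+2b_K\cdot\nabla\phi\bigr]\dd w\dd v .
\]
At $w=0$ the bracket equals $-\phi'/(4\pi|v|^2)$, and on this region its gradient in $w$ is $O(\varrho^{-4})$. By \eqref{eq:E} and the lower bound in \eqref{eq:two}, the integral is at most $-c_1\varrho^{-2}\int f\phi'\dd v+C\varrho^{-6}$.

With $c=c_1$ we obtain $\frac{\dd}{\dd t}\iint f\phi\le C\varrho^{-16/3}$. The lemma follows, since $\int_{t_1}^{t_2}\varrho^{-16/3}\dd t\le CR^{-7/3}$.
\end{proof}

\begin{lemma}\label{lem:persist}
For every $\delta>0$ there is $S=S(E,H,\delta)\ge3$ such that, if \eqref{eq:two} holds on $[t-S,t]$, then $\fd(t)\le\delta$.
\end{lemma}

\begin{proof}
Suppose not. After time translations there are solutions $f_n$ that satisfy \eqref{eq:two} on $[-S_n,0]$, with $S_n\to\infty$ and $\fd_n(0)>\delta$. Put $R_n=S_n^{1/6}$. By \eqref{eq:budget} there are times $t_n\in[-R_n,-3]$ with $\fd_n(t_n)\le C/R_n$. By Proposition~\ref{prop:quiet}, we may assume that $f_n(t_n)\to\cM\in\fM$ locally uniformly.

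Lemma~\ref{lem:slow} on $[-S_n,t_n]$ gives $M_{2R}(t_n)\le C(R_n^{-4}+R^{-7/3})\le CR^{-7/3}$ for $1\le R\le R_n$. Summing over dyadic shells, we obtain
\begin{equation}\label{eq:gap}
 \int_{\T^3}\int_{R<|v|<2R_n}|v|^2f_n(t_n)\dd v\dd x\le CR^{-1/3}\qquad(R\ge2).
\end{equation}

Let $\chi\in C_c^\infty(B_2)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B_1$. Put $\chi_n=\chi(\cdot/R_n)$ and
\[
 \ell_n=\chi_n\log\cM-(1-\chi_n)|v|,\qquad\cH_n(t)=\iint\bigl(f_n\log f_n-f_n\ell_n-f_n+e^{\ell_n}\bigr)\dd x\dd v\ge0 .
\]
We claim that $\cH_n(t_n)\to0$. For fixed $R$, the integrand tends to zero uniformly on $\{|v|\le R\}$. On $\{|v|>R\}$ we use
\[
 \log f_n\le\log K_0,\qquad e^{\ell_n}\le\cM+e^{-|v|},\qquad|\ell_n|\le C\la v^2\one_{\{|v|<2R_n\}}+|v| .
\]
By \eqref{eq:gap} and \eqref{eq:E}, this region contributes at most $CR^{-1/3}$. The claim follows.

The function $\ell_n-\log\cM$ vanishes on $B_{R_n}$, and its Hessian is bounded uniformly in $n$. Also $a[f_n]\le C$, by \eqref{eq:two} and \eqref{eq:E}. Since $\log\cM$ is a collision invariant, \eqref{eq:W2} gives
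\[
 \Bigl|\int Q(f_n,f_n)\ell_n\dd v\Bigr|\le C\int_{|v|\ge R_n}f_n\,a[f_n]\dd v\le CR_n^{-2}.
\]
The entropy inequality on $[t_n,0]\supset[-3,0]$ now yields
\[
 \delta<\cH_n(0)+\fd_n(0)\le\cH_n(t_n)+CR_n^{-2}|t_n|\longrightarrow0,
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $S$ be given by Lemma~\ref{lem:persist} for $\delta=\delta_0/2$. Fix an integer $N\ge C_{E,H}/\delta_0$ and put $T_0=N(S+3)$. We may assume $T>T_0$. By \eqref{eq:budget}, there is an interval $[t_0-S-3,t_0]\subset[0,T_0]$ on which the total dissipation is at most $\delta_0$. Then $\fd\le\delta_0$ on $[t_0-S,t_0]$.

Suppose that $\fd\le\delta_0$ on $[t_0-S,t]$ for some $t\ge t_0$. Then \eqref{eq:two} holds on this interval by Proposition~\ref{prop:quiet}, and Lemma~\ref{lem:persist} gives $\fd(t)\le\delta_0/2$. Since $\fd$ is continuous, it can never exceed $\delta_0$ after $t_0$. Hence \eqref{eq:two} holds on all of $[T_0,T)$.

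We now sharpen this bound. Given $\eta$, put $\theta=8/\eta$. Choose $R\ge C_1(E,\kappa)(\theta+\theta^{-1})$ so large that every $\cM\in\fM$ is at most $\eta$ outside $B_R$. Proposition~\ref{prop:upper}(a) gives $f\le\eta/2$ outside $B_R$ for $t\ge T_0+\theta$. By Proposition~\ref{prop:quiet}, there is $\delta>0$ such that $\fd(t)\le\delta$ implies $|f(t)-\cM|\le\eta$ on $\T^3\times B_R$ for some $\cM\in\fM$. Lemma~\ref{lem:persist} thus proves the first two assertions with $T_*=T_0+\theta+S(E,H,\delta)$.

Finally, let $T=\infty$. Lemma~\ref{lem:slow} gives $M_{2R}(t)\le M_R(T_0)+CR^{-7/3}$ for all $t\ge T_0$. The right-hand side is integrable against $R\dd R$ on $[1,\infty)$, so the energy is uniformly integrable. Every Maxwellian limit point of $f(t)$ therefore has the conserved momentum and energy, and these determine it.
\end{proof}

\section{Small periods and proof of Theorem~\ref{thm:early}(ii)}\label{sec:small}

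We use three results on the homogeneous equation.
\begin{itemize}
\item Smooth, compactly supported data launch global smooth, rapidly decaying solutions \cite[Theorem 1.2]{GS}.
\item Such solutions are bounded on each compact interval of positive times, by a constant depending only on the interval and on the mass, momentum, energy and entropy \cite[Theorem 1.1]{Xu}.
\item Consider weak solutions of mass one with finite energy that lie in $L^1_tL^\infty_v$. If a sequence of them is bounded in $L^1_tL^\infty_v$, and their data converge in the Wasserstein distance $W_2$ to the datum of another one, then the solutions converge to it in $W_2$ \cite[Theorem 2]{Fournier}.
\end{itemize}

Suppose that (ii) fails for some $\tau$. After time translations there are solutions $f_n$ on $[0,\tau]$, with periods tending to zero, such that $\|f_n(\tau)\|_{L^\infty}\to\infty$. By Proposition~\ref{prop:compact}, we may assume that $f_n\to\bar f$ in $L^1$. The limit is independent of $x$.

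\medskip
\noindent\emph{Step 1: the limit equation.} By part (i), there is $k_1\ge2E/c_0$ such that the sets $\{f_n>k_1\}$ lie in a fixed velocity ball for $t\ge\tau/2$. For $k\ge k_1$, the matrix $A[f_n\one_{\{f_n\le k\}}]$ is uniformly elliptic on this ball, as in the proof of Proposition~\ref{prop:upper}(b). The computation of Lemma~\ref{lem:entropy} with $p\equiv1$ gives, on $[\tau/2,\tau]$,
\begin{equation}\label{eq:trunc}
 \frac{\dd}{\dd t}\iint\psi_k(f_n)+c\iint\bigl|\nabla(\sqrt{f_n}-\sqrt k)_+\bigr|^2\le k\iint(f_n-k)_+\qquad(k\ge k_1).
\end{equation}
Take $k=k_1$. By \eqref{eq:E} and the Gagliardo--Nirenberg inequality, $f_n$ is then bounded in $L^{5/3}([\tau/2,\tau]\times\T^3\times\R^3)$. So \eqref{eq:trunc} holds for $\bar f$ in the sense of distributions in time.

By Young's inequality,
\[
 \iint_{|z|<\delta}\frac{f_nf_{n*}}{|z|}\dd v\dd w\le C\delta^{1/2}\|f_n\|_{L^{4/3}_v}^2\le C\delta^{1/2}\|f_n\|_{L^{5/3}_v}^{5/4}.
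\]
We may therefore pass to the limit in \eqref{eq:W2}. Thus $\bar f$ is a weak solution of the homogeneous equation on $[\tau/2,\tau]$, and we take it weakly continuous in time.

\medskip
\noindent\emph{Step 2: one interval of boundedness.} We follow \cite{GGIV}. Let $t_0\in(\tau/2,\tau)$ be a Lebesgue point of $\int\bar f^{5/3}\dd v$, and put $\tilde f(t,v)=\theta\bar f(t_0+\theta t,\theta^{1/2}v)$. For small $\theta$, this function satisfies \eqref{eq:trunc} on $(-1,0)$ for all $k\ge1$, with the same $c$. Let
\[
 Y_j=\int_{-(1+2^{-j})/2}^0\int\tilde f^{5/3}\one_{\{\tilde f>2-2^{-j}\}}\dd v\dd t ,
\]
so that $Y_0\le C\theta^{1/6}$. For $k=2-2^{-j}$ and $u=(\tilde f^{1/2}-k^{1/2})_+$ we have $u^2\le\psi_k(\tilde f)\le C\tilde f^{5/3}\one_{\{\tilde f>k\}}$. With a cutoff in time, \eqref{eq:trunc} bounds $\sup_t\|u\|_2^2+\int\|\nabla u\|_2^2\dd t$ on the next interval by $C^{j+1}Y_j$. The parabolic Sobolev inequality then gives $Y_{j+1}\le C^{j+1}Y_j^{5/3}$. For small $\theta$ we conclude that $Y_j\to0$, so $\bar f$ is bounded on $(t_0-\theta/2,t_0)$.

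\medskip
\noindent\emph{Step 3: continuation.} Fix $t_1$ in this interval. Let $t_2\in(t_1,\tau]$ be the supremum of the times $t$ such that $\bar f$ is bounded on $[t_1,t]$. Approximate $\bar f(t_1)$ in $L^1(\la v^2\dd v)$ by uniformly bounded, smooth, compactly supported probability densities.

The corresponding homogeneous solutions are uniformly bounded for a short time, since $\frac{\dd}{\dd t}\|\cdot\|_\infty\le\|\cdot\|_\infty^2$ by the maximum principle. They are uniformly bounded afterwards, up to time $\tau$, by \cite{Xu}. By \cite{Fournier}, they converge to $\bar f$ on $[t_1,t_2)$. Hence $\bar f\le K_1$ on $[t_1,t_2)$ for some $K_1<\infty$.

Now take $\theta=\min\{1/K_1,\ c_0/(2E),\ (t_2-t_1)/2\}$, and let $\varepsilon$ be given by Proposition~\ref{prop:upper}(b). Put $\sigma=\min\{\theta,\varepsilon/2\}$. For $t\le\tau$ with $|t-t_2|\le\sigma$, we have
\[
 \int_{t-\theta}^t\iint(f_n-\theta^{-1})_+\le\sigma+\|f_n-\bar f\|_{L^1}\le\varepsilon
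\]
once $n$ is large. So $\|f_n(t)\|_{L^\infty}\le4/\theta$ for all these $t$. If $t_2<\tau$, this contradicts the definition of $t_2$. If $t_2=\tau$, it contradicts $\|f_n(\tau)\|_{L^\infty}\to\infty$. This completes the proof of Theorem~\ref{thm:early}.\qed

\end{document}
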